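\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eH}{\mathcal{H}}
\newcommand{\eR}{\mathcal{R}}
\newcommand{\eX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sdot}{\! \cdot \!}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The geometry of spheres in nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the elements of length exactly $n$ in a nilpotent group with an arbitrary finite generating set, and determine how they are distributed. In step two, the sphere has $(d\sdot V+o(1))n^{d-1}$ elements, where $d$ is the growth degree and $V$ is the volume of the limit ball, and its counting measure converges to cone measure on the limit shape. This extends the theorem of Duchin, Leli\`evre and Mooney on $\Z^d$ and proves a conjecture of Duchin and Mooney on the Heisenberg group. In arbitrary step the same conclusions hold along a set of radii of density one, and they hold for all radii if the growth function is $Vn^d+O(n^{d-1})$. Finally, in every group of polynomial growth of degree $d\ge1$, the sphere of radius $n$ has $n^{d-1+o(1)}$ elements.
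\end{abstract}

\maketitle

\section{Introduction}

Pick an element of a finitely generated group at random from among those of word length $n$. How many choices were there, and where is the chosen element likely to be? If ``length $n$'' is replaced by ``length at most $n$,'' Pansu \cite{pansu} answered both questions for all nilpotent groups. For spheres, Duchin, Leli\`evre and Mooney \cite{dlm} answered them for $\Z^d$ with any generating set. We take up the nilpotent case.

Throughout, $\Gamma$ is an infinite group with identity $e$ and a finite symmetric generating set $S$. We write $|x|$ for word length, $B_n$ and $S_n$ for the ball and sphere of radius $n$, and $\beta(n)=\#B_n$, $\sigma(n)=\#S_n$.

When $\Gamma$ is nilpotent, it has a large-scale model: a graded nilpotent Lie group $G$ with dilations $\delta_t$ and a Carnot--Carath\'eodory metric determined by $S$ (see \S\ref{sec:metric}). Let $L$ be the unit sphere of this metric, and for $A\subseteq L$ let $\hat A=\{\delta_ty: y\in A,\ 0\le t\le1\}$. Then $\beta(n)\sim Vn^d$, where $V=\Vol(\hat L)$ and $d$ is the growth degree. As in \cite{dlm}, \emph{cone measure} on $L$ is
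$$\mu(A)=\Vol(\hat A)/V.$$
Call $f:\Gamma\to\R$ \emph{size-like of order $k\ge0$} if $f(x)=f_\infty(x)+o(|x|^k)$ as $x\to\infty$, where $f_\infty:G\to\R$ is continuous away from the origin and $f_\infty(\delta_ty)=t^kf_\infty(y)$.

\begin{theorem}[Sphere averages]\label{main}
Let $\Gamma$ be nilpotent, with any finite symmetric generating set. There is a set $\eR\subseteq\N$ of natural density one such that, as $n\to\infty$ in $\eR$,
$$\sigma(n)=(d\sdot V+o(1))\,n^{d-1}
\quad\text{and}\quad
\frac1{\sigma(n)}\sum_{x\in S_n}f(x)=\Bigl(\int_Lf_\infty\,d\mu+o(1)\Bigr)n^k$$
for every size-like $f$ of order $k$. One can take $\eR=\N$ if $\Gamma$ has step at most two, and more generally whenever
\begin{equation}\label{volconj}
\beta(n)=Vn^d+O(n^{d-1}).
\end{equation}
\end{theorem}

For $\Gamma=\Z^d$ this is the limit formula of \cite{dlm}. Duchin and Mooney \cite{dm} obtained the limit measure for the Heisenberg group with its standard generators, and conjectured that cone measure is the limit for all its generating sets. Theorem~\ref{main} confirms this, and does the same for every group of step two. The estimate \eqref{volconj} is a theorem of Stoll \cite{stoll} in step two and a folklore conjecture in general \cite{bld}. So that conjecture, which on its face bounds only the order of $\sigma(n)$, in fact implies the exact asymptotics and the equidistribution of spheres.

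Our second theorem controls every sphere, with no hypothesis on the step.

\begin{theorem}[Spherical growth]\label{growth}
If $\Gamma$ is nilpotent, then $\liminf \sigma(n)/n^{d-1}=d\sdot V$. If $\Gamma$ is any group of polynomial growth of degree $d\ge1$, then
$$\sigma(n)=n^{d-1+o(1)}.$$
\end{theorem}

In other words, balls are F\o lner sets with the best possible exponent: $\sigma(n)/\beta(n)=n^{-1+o(1)}$. For nilpotent groups of step $r\ge3$, the best general upper bound we know of in the literature is $\sigma(n)=O(n^{d-1/r})$.

We expect that $\eR=\N$ is allowed in every nilpotent group, but we have not proved it. In step three and higher we do not exclude a sparse set of radii at which $\sigma(n)$ is too large by a factor $n^{o(1)}$. We also prove no rate of convergence in Theorem~\ref{main}, whereas \cite{dlm} gives error terms for $\Z^d$.

\section{The sphere problem}

The obvious way to count a sphere is to subtract one ball from the next. In a doubling geodesic space this sort of boundary layer is smaller than the ball by some power of $n$; see \cite{tessera}. For nilpotent groups of step $r\ge 3$, Breuillard and Le Donne \cite{bld} proved $\beta(n)=Vn^d+O(n^{d-2/(3r)})$, Gianella \cite{gianella} improved the saving to $1/r$, and Bodart \cite{bodart} obtained power savings for virtually nilpotent groups. Subtraction turns each of these into a bound on $\sigma(n)$.

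Even \eqref{volconj} does not give an asymptotic formula this way, since its error term is as large as the sphere. The difficulty is real. In Cannon's example, discussed in \cite[\S2]{dlm}, a virtually abelian group has a spherical growth function that oscillates between two linear functions. So nilpotence cannot be weakened to virtual nilpotence in Theorem~\ref{main}. The same example shows why rationality of the growth series, known for the Heisenberg group with any generators \cite{ds}, does not settle the matter.

The arguments of \cite{dlm,dm} rest on a description of geodesics, which is not available in general. We use three softer arguments.

First, we measure the flux of a generator through a sphere. This shows that no part of a sphere can be too small. Since the sizes of spheres add up to a known quantity, few spheres can be too large. The inequality here is lower semicontinuity of perimeter, proved by the usual duality. Mukherjee \cite{mukherjee} uses that method for vertex boundaries of general sets in his work on isoperimetric profiles. What makes it sharp for balls is the eikonal equation.

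Second, to rule out isolated large spheres, we look at word length from a random point near $S_n$. In the limit we get an invariant measure on horofunctions, and \eqref{volconj} says that it has only finitely much excess mass. We prove that finite excess is zero excess. Polynomial recurrence takes over the role that commutativity plays in $\Z^d$. (For the relation between horofunctions of nilpotent groups and faces of the generating polytope, see Walsh \cite{walsh}.)

Third, for Theorem~\ref{growth}, we show that at most scales one can walk from a point of $S_n$ into the ball along the powers of a single element. This uses an error-correction device from the regularity theory of sub-Riemannian geodesics, due to Leonardi and Monti \cite{lm} and developed by Hakavuori and Le Donne \cite{hld}.

\section{The limit metric}\label{sec:metric}

Let $\Gamma_0$ be a nilpotent subgroup of finite index in $\Gamma$, with $\Gamma_0=\Gamma$ if $\Gamma$ is nilpotent. Lengths are always measured with respect to $S$. Modulo its finite torsion subgroup, $\Gamma_0$ is a lattice in a simply connected nilpotent Lie group. We identify this group with its Lie algebra and suppress the map from $\Gamma_0$ to it.

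Split the Lie algebra as $W_1\oplus\dots\oplus W_r$, where $W_j\oplus\dots\oplus W_r$ is the $j$th term of the lower central series. Let $\delta_t$ act on $W_j$ by $t^j$, and let $\pi$ be the projection to $W_1$. As $t\to\infty$, the polynomial group laws $\delta_{1/t}(\delta_tx\cdot\delta_ty)$ converge coefficient by coefficient to a law $x*y$, which defines the graded group $G$. The map $\pi$ is a homomorphism for both laws, and $d=\sum j\dim W_j$. We normalize Lebesgue measure $\Vol$ so that $\Gamma_0$, counted with multiplicity, has density one.

A norm $\|\cdot\|$ on $W_1$ defines a left-invariant Carnot--Carath\'eodory metric $\dist$ on $G$. Put $\rho(y)=\dist(0,y)$. Then $\rho(\delta_ty)=t\rho(y)$ and $\|\pi y\|\le\rho(y)$, with equality on $W_1$.

\begin{theorem}[Pansu \cite{pansu}; see also {\cite[Theorem 6.2]{breuillard}}]
There is a norm on $W_1$ for which $|x|/\rho(x)\to1$ as $x\to\infty$ in $\Gamma_0$. If $\Gamma_0=\Gamma$, its unit ball is the convex hull $Q$ of $\pi(S)$.
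\end{theorem}

We use this norm from now on, and set $L=\{\rho=1\}$. If $t_i\to\infty$ and $x_i,y_i\in\Gamma_0$ satisfy $\delta_{1/t_i}x_i\to x$ and $\delta_{1/t_i}y_i\to y$, then
\begin{equation}\label{scaling}
\delta_{1/t_i}(x_iy_i)\to x*y\qquad\text{and}\qquad |x_i|/t_i\to\rho(x).
\end{equation}
Also $\delta_{1/t_i}(g^{k_i})\to t\,\pi(g)$ when $g\in\Gamma_0$ and $k_i/t_i\to t$. Taking $t_i=k_i$ and conjugating, we find that for fixed $g\in\Gamma_0$,
\begin{equation}\label{conj}
|g^{-k}yg^k|/k\to0\quad\text{when $y\in\Gamma_0$, $k\to\infty$ and $|y|/k\to0$.}
\end{equation}

We need two facts about $\rho$. The first is the eikonal equation (compare \cite{msc}), in integrated form. For $s\in S$, let $X_s$ be the left-invariant vector field on $G$ with value $\pi(s)$ at the origin. From here on we abbreviate
$$\kappa=d\sdot V.$$

\begin{lemma}[Divergence formula]\label{div}
Let $\Gamma$ be nilpotent. There are Borel functions $\xi_s:L\to[-1,1]$, with $\max_{s\in S}\xi_s=1$ almost everywhere for $\mu$, such that for all smooth $\phi$,
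$$\int_{\hat L}X_s\phi\,d\Vol=\kappa\int_L\phi\,\xi_s\,d\mu.$$
\end{lemma}

\begin{proof}
The function $\rho$ is $1$-Lipschitz. By Pansu's differentiation theorem \cite{pansu89}, for almost every $x$ there is a linear form $\lambda_x$ on $W_1$ with
$$\rho(x*y)=\rho(x)+\lambda_x(\pi y)+o(\rho(y)).$$
Clearly $|\lambda_x|\le1$ on $Q$. Taking $x*y$ on a geodesic from $x$ to the origin shows that $\max_Q\lambda_x=1$, and this maximum is attained in $\pi(S)$. Since $\lambda_x$ is unchanged when $x$ is dilated, $\xi_s(x)=\lambda_x(\pi s)$ is defined $\mu$-almost everywhere on $L$.

Let $\eta$ be continuous, equal to $1$ on $[0,1]$ and $0$ on $[1+\epsilon,\infty)$, and linear in between. The flow of $X_s$ preserves volume, and $\rho$ is Lipschitz along it. So
$$\int_G\eta(\rho)X_s\phi\,d\Vol=\frac1\epsilon\int_{1<\rho<1+\epsilon}\phi\,X_s\rho\,d\Vol.$$
In polar coordinates $d\Vol=\kappa\,t^{d-1}dt\,d\mu$. Let $\epsilon\to0$.
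\end{proof}

By a \emph{ray} we mean an isometric embedding $\gamma:[0,\infty)\to G$ with $\gamma(0)=0$. Its Busemann function is the decreasing limit
$$b_\gamma(y)=\lim_{T\to\infty}\bigl(\dist(y,\gamma(T))-T\bigr).$$
The second fact is a version for Busemann functions of the theorem on infinite geodesics in \cite{hld}.

\begin{lemma}[Straightening]\label{straight}
Let $\gamma$ be a ray, and suppose that every linear form on $W_1$ that is bounded on $\pi\gamma$ vanishes on $\pi\gamma$. Then there is a unit vector $v\in W_1$ with $b_\gamma(tv)=-t$ for all $t\ge0$.
\end{lemma}

\begin{proof}
In this proof juxtaposition denotes the product in $G$, and $b=b_\gamma$. Let $U=U_1$ be the span of $\pi\gamma$, and put $U_{k+1}=[U_k,U]$ and $H_k=\bigoplus_{j\ge k}U_j$. The curve $\gamma$ is horizontal with derivative in $U$, so it lies in the group $H_1$.

We show by descending induction on $k\ge2$ that $b|_{H_1}$ is constant on cosets of $H_k$. This is trivial for $k>r$. Assume it for $k+1$, and compute modulo $H_{k+1}$, so that $U_k$ is central.

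Let $z\in U_k$, $y\in U_{k-1}$ and $T\le T'$, and put $g=\gamma(T)^{-1}\gamma(T')$. Then
$$\gamma(T)\,z\,ygy^{-1}=\gamma(T')\,(z+[y,\pi g]).$$
Since $b$ is $1$-Lipschitz and $\rho(g)=T'-T$,
\begin{equation}\label{correct}
b(\gamma(T)z)+T\ \le\ b\bigl(\gamma(T')(z+[y,\pi g])\bigr)+T'+2\rho(y).
\end{equation}
With $y=0$, this shows that $b(\gamma(T)z)+T$ increases with $T$. Its limit $\psi(z)$ satisfies $\psi(0)=0$ and $|\psi(z+z')-\psi(z)|\le\rho(z')$.

Let $U'$ be the subspace of those $u\in U$ with $\psi(z+[y,u])=\psi(z)$ for all $y\in U_{k-1}$ and $z\in U_k$. Suppose $U'\ne U$. By hypothesis, $\pi\gamma$ is unbounded modulo $U'$. So for each $T\geq 1$ we can choose $T'$ with $\pi g\in\lambda_Tu_T+U'$, where $\lambda_T\ge T$ and $u_T$ is a unit vector in a fixed complement of $U'$. Applying \eqref{correct} with $y/\lambda_T$ in place of $y$ gives
$$b(\gamma(T)z)+T\le\psi(z+[y,u_T])+2\rho(y/\lambda_T).$$
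Thus a limit point $u$ of the $u_T$ satisfies $\psi(z)\le\psi(z+[y,u])$ for all $y$ and $z$. Using $-y$ as well, we get $u\in U'$, a contradiction. Hence $U'=U$ and $\psi=0$.

For $x\in H_1$, centrality of $z$ now gives
$$b(xz)\le b(\gamma(T)z)+\dist(x,\gamma(T))\le\dist(x,\gamma(T))-T.$$
So $b(xz)\le b(x)$, and replacing $z$ by $-z$ gives equality. This completes the induction.

The case $k=2$ yields $b(\pi\gamma(T))=b(\gamma(T))=-T$. The vector $v_T=\pi\gamma(T)/T$ has norm at most one, so $b(tv_T)\le-t$ for $0\le t\le T$. Let $v$ be a limit point of the $v_T$. Since $b\ge-\rho$, we have $\|v\|=1$ and $b(tv)=-t$.
\end{proof}

\section{The limit measure}\label{sec:measure}

In this section $\Gamma$ is nilpotent. Let $\mu_n$ be the image of the uniform probability measure on $S_n$ under $\delta_{1/n}$.

\begin{theorem}[Weak convergence]\label{weak}
We have $\liminf\sigma(n)/n^{d-1}=\kappa$. Along a set of radii of density one, $\sigma(n)/n^{d-1}\to\kappa$ and $\mu_n\to\mu$ weakly. If \eqref{volconj} holds, both limits hold along all radii.
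\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
The sets $\delta_{1/n}S_n$ eventually lie in any given neighborhood of $L$, and $n^{-k}f(x)=f_\infty(\delta_{1/n}x)+o(1)$ uniformly on $S_n$. So the formula for averages follows from weak convergence. In step at most two, \eqref{volconj} holds by \cite{stoll}.
\end{proof}

\subsection{Almost all radii}

Using Lemma~\ref{div}, fix a Borel partition $L=\bigsqcup_{s\in S}A_s$ such that $\xi_s=1$ almost everywhere on $A_s$, and $A_s=\emptyset$ if $\pi(s)=0$.

\begin{lemma}[Flux]\label{flux}
For $s\in S$ and smooth $\phi$ on $G$,
$$\lim_{n\to\infty}\frac1{n^{d-1}}\sum_{x\in\Gamma}\phi(\delta_{1/n}x)\bigl(\one_{B_n}(x)-\one_{B_n}(xs)\bigr)=\kappa\int_L\phi\,\xi_s\,d\mu.$$
\end{lemma}

\begin{proof}
The sum equals $\sum_{x\in B_n}\bigl(\phi(\delta_{1/n}x)-\phi(\delta_{1/n}(xs^{-1}))\bigr)$. The rescaled group laws converge smoothly on compact sets, and $n\,\delta_{1/n}(s^{-1})\to-\pi(s)$. So each term is $\frac1n\bigl(X_s\phi(\delta_{1/n}x)+o(1)\bigr)$, uniformly in $x\in B_n$. By Pansu's theorem, $n^{-d}$ times counting measure on $\delta_{1/n}B_n$ converges weakly to $\Vol$ on $\hat L$. The limit is therefore $\int_{\hat L}X_s\phi\,d\Vol$, and Lemma~\ref{div} applies.
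\end{proof}

Let $S_n^+$ be the set of points of $S_n$ that have a neighbor in $S_{n+1}$.

\begin{prop}[Lower bound]\label{lower}
For smooth $\phi\ge0$,
$$\liminf_{n\to\infty}\frac1{n^{d-1}}\sum_{x\in S_n^+}\phi(\delta_{1/n}x)\ \ge\ \kappa\int_L\phi\,d\mu.$$
\end{prop}

\begin{proof}
Choose compact subsets of the $A_s$ whose union has measure at least $1-\epsilon$. Choose smooth functions $0\le\psi_s\le1$ with disjoint supports, equal to one on these subsets. Apply Lemma~\ref{flux} to $\phi\psi_s$ and sum over $s$. Since $\one_{B_n}(x)-\one_{B_n}(xs)\le\one_{S_n^+}(x)$, the lower limit is at least $\kappa\bigl(\int\phi\,d\mu-2\epsilon\max_L\phi\bigr)$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of the first two assertions of Theorem~\ref{weak}]
Taking $\phi=1$ gives $\sigma(n)\ge(\kappa-o(1))n^{d-1}$. On the other hand,
$$\sum_{j=1}^n\bigl(\sigma(j)-\kappa j^{d-1}\bigr)=\beta(n)-Vn^d+O(n^{d-1})=o(n^d).$$
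The negative terms contribute $o(n^d)$, so $\sum_{j\le n}|\sigma(j)-\kappa j^{d-1}|=o(n^d)$. Thus for each $\epsilon>0$, the radii with $|\sigma(n)/n^{d-1}-\kappa|>\epsilon$ have density zero. A diagonal argument gives a set of density one along which $\sigma(n)/n^{d-1}\to\kappa$.

Along \emph{any} sequence of radii with this property, Proposition~\ref{lower} applied to $\phi$ and $1-\phi$, for smooth $0\le\phi\le1$, shows that $\mu_n\to\mu$.
\end{proof}

\subsection{All radii}

Let $\eH$ be the space of $1$-Lipschitz functions $h:\Gamma\to\Z$, with the topology of pointwise convergence. We do not normalize $h(e)$. Thus $\eH$ is the disjoint union of the compact open sets $\eH_k=\{h(e)=k\}$. The group acts on the right by $h^g(y)=h(gy)$. Say that $h$ \emph{descends} if every $y\in\Gamma$ has a neighbor at which $h$ is smaller.

\begin{theorem}[Rigidity]\label{rigid}
Let $m$ be a $\Gamma$-invariant Borel measure on $\eH$, concentrated on descending functions, with $\sup_km(\eH_k)<\infty$. Let $s\in S$ have $\pi(s)\ne0$, and put
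$$D=\{h: h(s)\ne h(e)+1\}.$$
If $m(D)<\infty$, then $m(D)=0$.
\end{theorem}

We first explain why this suffices.

\begin{proof}[Proof of the last assertion of Theorem~\ref{weak}]
Assume \eqref{volconj}. It is enough to show that every sequence $n_i\to\infty$ has a subsequence along which $\sigma(n_i)/n_i^{d-1}\to\kappa$.

Define a measure on $\eH\times G$ by putting mass $n_i^{1-d}$ at the point
$$\bigl(\,y\mapsto|xy|-n_i,\ \ \delta_{1/n_i}x\,\bigr)$$
for each $x\in\Gamma$. The mass of $\eH_k\times G$ is $\sigma(n_i+k)/n_i^{d-1}$, which is bounded in $i$ by \eqref{volconj}. Pass to a subsequence along which these measures converge weakly on each $\eH_k\times G$, and call the limit $\tilde m$.

The measure $\tilde m$ is concentrated on pairs consisting of a descending function and a point of $L$. It is invariant under the action of $\Gamma$ on the first factor, since $\delta_{1/n}(xg)-\delta_{1/n}x\to0$ uniformly for $|x|\le2n$. Put
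$$a_k=\tilde m(\eH_k\times L)=\lim_i\sigma(n_i+k)/n_i^{d-1}.$$
Proposition~\ref{lower} gives $a_k\ge\kappa$. By \eqref{volconj}, $\sum_{|k|\le K}a_k\le(2K+1)\kappa+C$ with $C$ independent of $K$. Hence $\sum_{k\in\Z}(a_k-\kappa)\le C$.

For $s\in S$, define an invariant measure on $\eH$ by $m_s(\,\cdot\,)=\tilde m(\,\cdot\times A_s)$. Lemma~\ref{flux}, at the radii $n_i+k$, gives an identity between finite measures on $L$. Evaluated on $A_s$, it reads
\begin{equation}\label{balance}
m_s\{h(e)=k,\ h(s)=k+1\}-m_s\{h(e)=k+1,\ h(s)=k\}=\kappa\,\mu(A_s).
\end{equation}
Therefore
$$\sum_{s\in S}m_s\{h(e)=k,\ h(s)\ne k+1\}\le a_k-\kappa,$$
which is summable in $k$. By Theorem~\ref{rigid}, $h(s)=h(e)+1$ almost everywhere for $m_s$. Now \eqref{balance} says that $m_s(\eH_k)=\kappa\mu(A_s)$. Summing over $s$ gives $a_0=\kappa$.
\end{proof}

\subsection{Tools}

The proof of Theorem~\ref{rigid} uses three lemmas and a recurrence theorem. The first lemma is standard.

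\begin{lemma}[Products of powers]\label{powers}
If a nilpotent group is generated by a finite set $F$, there is a constant $K$ such that every element of $F$-length at most $\ell$ is a product of at most $K$ powers $w^t$, with $w\in F$ and $|t|\le K\ell$.

Consequently, for finite $F\subseteq\Gamma$, there is a constant $K'$ such that every element of the normal closure of $F$ is a product of at most $K'$ elements $gw^tg^{-1}$, with $w\in F$, $t\in\Z$ and $|g|\le K'$.
\end{lemma}

\begin{proof}
We may assume the group is free nilpotent, and induct on the step $r$. After treating the quotient by the last term of the lower central series, we are left with a central element whose coordinates are $O(\ell^r)$. Expand these in base $\ell$ and use $[w_1^{t_1},\dots,w_r^{t_r}]=[w_1,\dots,w_r]^{t_1\cdots t_r}$. For the second statement, subgroups of $\Gamma$ are finitely generated, so the normal closure is generated by finitely many conjugates of elements of $F$.
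\end{proof}

The next lemma is a weak form of known shape theorems for cocycles; see \cite{cf}.

\begin{lemma}[Cocycles are nearly linear]\label{cocycle}
Let $\Gamma$ act on the right on a finite measure space, preserving the measure. Let $c$ be a measurable function with $c(gg',\omega)=c(g,\omega)+c(g',\omega^g)$ and $|c(g,\omega)|\le|g|$. Let $\xi(g)$ be the conditional expectation of $c(g)=c(g,\cdot)$ on the invariant sets. Then $\xi$ is almost everywhere a homomorphism $\Gamma\to\R$, and
$$\frac1\ell\max_{|g|\le\ell}|c(g)-\xi(g)|\to0\quad\text{in $L^1$.}$$
\end{lemma}

\begin{proof}
The cocycle identity shows that $\xi$ is a homomorphism. For $w\in S$, the functions $c(w^t)/t$ converge in $L^1$ by the mean ergodic theorem. The limit is $\Gamma$-invariant, because $|c(gw^t)-c(w^t)|\le|w^{-t}gw^t|=o(t)$ by \eqref{conj}. So the limit is $\xi(w)$. Lemma~\ref{powers} then gives $\max_{|g|\le\ell}\|c(g)-\xi(g)\|_1=o(\ell)$. To bring the maximum inside the norm, note that $c-\xi$ is $2$-Lipschitz in $g$, and that $B_\ell$ is covered by a number of balls of radius $\epsilon\ell$ that is bounded in terms of $\epsilon$.
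\end{proof}

\begin{lemma}[Positive words fill balls]\label{positive}
Let $\Lambda$ be a nilpotent group generated by a finite set $F$. Let $F^*$ be the monoid generated by $F$, and let $B^F_j$ be the ball of radius $j$ for $F\cup F^{-1}$. There is a constant $C$ such that for each $j\ge1$, some $g\in B^F_{Cj}$ satisfies $gB^F_j\subseteq F^*$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is free nilpotent on $F$ and that $j=2^k$. Let $\theta$ be the endomorphism that squares each generator. It is the restriction of the dilation $\delta_2$, its image has finite index, and $\theta(F^*)\subseteq F^*$.

The monoid $F^*$ maps onto every finite quotient of $\Lambda$, so it contains a finite set of representatives for the right cosets of $\theta(\Lambda)$. Using these $k$ times, we write any $x\in B^F_{2^k}$ as $x=\theta^k(x')u$, where $u$ is a positive word of length $O(2^k)$. Then $\theta^k(x')$ has length $O(2^k)$. Since word length is comparable to a homogeneous norm, $x'$ lies in a finite set $E$ that does not depend on $k$.

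A nilpotent group contains no free subsemigroup of rank two, so any two elements of $F^*$ have a common left multiple. By Ore's theorem, $\Lambda=(F^*)^{-1}F^*$ and the elements of $E$ have a common denominator: $g_0E\subseteq F^*$ for some $g_0$. Take $g=\theta^k(g_0)$. Then $gx=\theta^k(g_0x')u\in F^*$.
\end{proof}

Finally, we need the following special case of Leibman's multiple recurrence theorem.

\begin{theorem}[Leibman \cite{leibman}]\label{leibman}
Let $T_1,\dots,T_k$ be invertible measure-preserving transformations of a finite measure space $(\Omega,m)$ that generate a nilpotent group. Let $q_1,\dots,q_k$ be integer-valued polynomials vanishing at zero, and put $p(t)=T_1^{q_1(t)}\cdots T_k^{q_k(t)}$. If $m(A)>0$, then
$$\liminf_{N\to\infty}\frac1N\sum_{t=1}^Nm\bigl(A\cap p(t)^{-1}A\bigr)>0.$$
\end{theorem}

\subsection{Rigidity}

We now prove Theorem~\ref{rigid}. Since $\Gamma$ is countable, a statement that holds for almost every $h$ also holds, for almost every $h$, at all the translates $h^g$. We use this without comment.

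\emph{There is no $\Gamma$-invariant set of finite positive measure.} Indeed, on such a set we could apply Lemma~\ref{cocycle} to $c(g,h)=h(g)-h(e)$. Since $h(w^t)$ has the same distribution as $h(e)$, the functions $c(w^t)/t$ tend to zero in measure, so $\xi=0$. But $\min_{|g|\le\ell}c(g,h)=-\ell$ when $h$ descends.

Let $Z$ be the intersection of $\ker\pi$ with the normal closure of $s$. It is normal, and $s$ is central modulo $Z$. By Lemma~\ref{powers}, and because $\pi(s)\ne0$, every $z\in Z$ can be written as
\begin{equation}\label{zword}
z=\prod_{i=1}^{K}g_is^{t_i}g_i^{-1},\qquad|g_i|\le K,\quad\sum t_i=0,
\end{equation}
with $K$ independent of $z$.

\medskip\noindent
\emph{Step 1. Up to a null set, $\eH$ is a countable union of $Z$-invariant sets of finite measure.}

Define
$$\Delta(g,t)=\sup_k\ m\bigl(\{h(e)\le k\}\,\triangle\,\{h(g)\le k+t\}\bigr).$$
By invariance, $\Delta(gg',t+t')\le\Delta(g,t)+\Delta(g',t')$ and $\Delta(g^{-1},-t)=\Delta(g,t)$. For $w\in S$ we have $\Delta(w,0)\le2\sup_km(\eH_k)$. Moreover,
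\begin{equation}\label{drop}
\Delta(s^t,t)\le2m(D)\qquad\text{for all }t.
\end{equation}
To see this for $t>0$, note that $h(s^j)-j$ is nonincreasing in $j$. So a function in the symmetric difference has $h(s^j)-j>k\ge h(s^{j+1})-(j+1)$ for some $0\le j<t$. Then $h^{s^j}\in D\cap(\eH_{k+j+1}\cup\eH_{k+j+2})$, and summing over $j$ gives \eqref{drop}.

By \eqref{zword}, there is a constant $C$ with $\Delta(z,0)\le C$ for all $z\in Z$. Let $\Omega$ be the complement of the essential union of all $Z$-invariant sets of finite measure, and put $A=\Omega\cap\{|h(e)|\le k\}$. The $Z$-orbit of $\one_A$ stays within $\sqrt{2C}$ of $\one_A$ in $L^2$. The element of least norm in its closed convex hull is invariant, so it is zero by the definition of $\Omega$. Hence $m(A)\le2C$ for every $k$. Thus $\Omega$ itself has finite measure, and so it is null.

\medskip\noindent
\emph{Step 2. For almost every $h$, the monotone limits
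$$h^+(g)=\lim_{t\to\infty}\bigl(h(gs^t)-t\bigr),\qquad h^-(g)=\lim_{t\to\infty}\bigl(h(gs^{-t})+t\bigr)$$
are finite and $1$-Lipschitz.}

Note that $h^+\le h\le h^-$ and $h^\pm(gs)=h^\pm(g)+1$. Suppose that for some $w\in S$ and integers $a\le b$, the set
$$A=\{h(e)=b,\ \ h^+(e)=a,\ \ h^+(w)\le a-2\}$$
has positive measure. Let $p(t)=s^tws^{-t}w^{-1}$. By the Hall--Petresco formula applied to $s$ and $ws^{-1}w^{-1}$, we have $p(t)=\prod_{j\ge1}z_j^{\binom tj}$ for finitely many fixed $z_j\in Z$. By Step 1 and Theorem~\ref{leibman}, there is a $c>0$ such that
$$m\{h\in A: h^{p(t)}\in A\}\ge c\quad\text{for infinitely many }t>0.$$
For $h$ in this set, $h^+(s^tws^{-t})\le a-2$, while $a+t\le h(s^t)\le b+t$. Therefore
$$h^+(s^tw)\le a+t-2<a+t-1\le h(s^tw)\le b+t+1.$$
So $h^{s^tw}$ lies in one of the sets $\{h(e)=j,\ h^+(e)<j\}$ with $a+t-1\le j\le b+t+1$. Looking at the first place along $e,s,s^2,\dots$ where $h$ fails to increase, we see that such a set has measure at most $\sum_{i\ge j}m(D\cap\eH_i)$. This tends to zero as $j\to\infty$, and there are only $b-a+3$ values of $j$. We have a contradiction.

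Thus $h^+(w)\ge h^+(e)-1$ almost everywhere, and $h^+$ is either finite and $1$-Lipschitz or identically $-\infty$. The set on which it is identically $-\infty$ is invariant. Its intersection with $\{h(e)>k\}$ lies in the increasing union over $t$ of the sets $\{h(e)>k,\ h(s^t)\le k+t\}$. By \eqref{drop} it has measure at most $2m(D)$, so it is null.

The argument for $h^-$ is the same, with $(-h,s^{-1})$ in place of $(h,s)$. (Descent was used only to exclude invariant sets of finite measure.)

\medskip\noindent
\emph{Step 3. Descending paths eventually use only the generators in one face.}

By Step 2 and \eqref{zword}, $h^+$ has uniformly bounded oscillation on cosets of $Z$. Put
$$\bar h(g)=\min_{z\in Z}h^+(zg).$$
Then $\bar h\in\eH$ and $\bar h\le h$. Since $s$ is central modulo $Z$, we have $\bar h(sg)=\bar h(gs)=\bar h(g)+1$. By Fatou's lemma,
$$m\{h^+(e)=k\}\le\liminf_t m\{h(s^t)=k+t\}\le\sup_jm(\eH_j).$$
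Hence the sets $\Omega_k=\{\bar h(e)=k\}$ have finite measure.

Translation by $s$ carries $\Omega_k$ to $\Omega_{k+1}$ and does not change $\bar h-\bar h(e)$. So the image of $m$ under $h\mapsto(\bar h-\bar h(e),\bar h(e))$ is the product of a finite measure $P$ on $\eH_0$ with counting measure on $\Z$. Invariance of $m$ implies that $P$ is invariant under the action $u\mapsto u^g-u(g)$.

Apply Lemma~\ref{cocycle} to $c(g,u)=u(g)$. We obtain a homomorphism $\xi:\Gamma\to\R$, depending invariantly on $h$, such that almost everywhere
\begin{equation}\label{sublinear}
\liminf_{\ell\to\infty}\frac1\ell\max_{|g|\le\ell}|\bar h(g)-\xi(g)|=0.
\end{equation}
We have $\xi\le1$ on $S$. Let $F=\{w\in S:\xi(w)=1\}$, which contains $s$. There are finitely many possibilities for $F$, so by restricting $m$ to an invariant set we may assume that $F$ is constant. For $w\in F$, the function $u(w)$ is at most $1$ and has conditional mean $1$. Thus, almost everywhere,
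\begin{equation}\label{tight}
\bar h(gw)=\bar h(g)+1\qquad(g\in\Gamma,\ w\in F).
\end{equation}
So $\bar h-\xi$ is $2$-Lipschitz and invariant under right multiplication by $F$. By Lemma~\ref{powers}, its oscillation on each coset of the normal closure of $F$ is at most a constant $C'$.

Since $h$ descends, there is a path $y_0=e$, $y_{j+1}=y_jw_j^{-1}$, with $w_j\in S$ and $h(y_j)=h(e)-j$. We claim that \eqref{sublinear} forces $w_j\in F$ for all large $j$. Let $\eta=\min_{w\in S\setminus F}(1-\xi(w))>0$. If exactly $\ell$ of $w_0,\dots,w_{j-1}$ lie outside $F$, then
$$(\bar h-\xi)(y_j)\le h(e)-\sum_{i<j}\bigl(1-\xi(w_i)\bigr)\le h(e)-\eta\ell.$$
Deleting the letters in $F$ from $y_j$ leaves an element $y'$ in the same coset of the normal closure, with $|y'|\le\ell$ and $(\bar h-\xi)(y')\le h(e)-\eta\ell+C'$. If infinitely many $w_j$ were outside $F$, this would happen for every $\ell$, contradicting \eqref{sublinear}.

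\medskip\noindent
\emph{Step 4. A path in the face can be replaced by powers of $s$.}

Fix an integer $c\ge0$. Let $Y_c$ be the set of $h$ for which there is an infinite path from $e$, with steps in $F^{-1}$, along which $h-\bar h\le c$. This set is Borel, by K\"onig's lemma. By \eqref{tight}, $h-\bar h$ does not increase under right multiplication by $F$, so $h\in Y_c$ implies $h^u\in Y_c$ for all $u\in F^*$.

Let $\Lambda=\langle F\rangle$. We claim that for almost every $h\in Y_c$, the whole orbit $h^\Lambda$ lies in $Y_c$. The restriction of $\xi$ to $\Lambda$ is the exponent sum in the generators $F$. By \eqref{tight}, its kernel $\Lambda_0$ preserves each $\Omega_k$.

Let $h\in Y_c$ and $j\ge1$, and take $g$ as in Lemma~\ref{positive}. Then $g\in F^*$ and $0\le\xi(g)\le Cj$. Following the given path for $\xi(g)$ steps, we reach a point $u^{-1}$ with $h^{u^{-1}}\in Y_c$. So $g'=u^{-1}g$ lies in $\Lambda_0\cap B^F_{2Cj}$, and
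\begin{equation}\label{hole}
h^{g'b}\in Y_c\qquad\text{for all }b\in B^F_j.
\end{equation}
Let $\Omega'$ be the set of $h\in\Omega_k$ whose $\Lambda$-orbit is not contained in $Y_c$. It is $\Lambda_0$-invariant and has finite measure. For $h\in\Omega'$, let $R(h)<\infty$ be the least $F$-length of an element $b\in\Lambda$ with $h^b\notin Y_c$.

Let $E_j$ be a maximal $j/2$-separated subset of $\Lambda_0\cap B^F_{2Cj}$, in the word metric of $\Lambda$. Its cardinality is bounded independently of $j$, because $\Lambda$ is doubling. By \eqref{hole}, each $h\in Y_c\cap\Omega'$ has $R(h^p)>j/2$ for some $p\in E_j$. Hence
$$m(Y_c\cap\Omega')\le\#E_j\cdot m\{h\in\Omega': R(h)>j/2\}\longrightarrow0,$$
which proves the claim. In particular, almost every $h\in Y_c$ has $(h-\bar h)(s^{-t})\le c$ for all $t$, that is,
\begin{equation}\label{back}
h^-(e)\le\bar h(e)+c.
\end{equation}

\medskip\noindent
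\emph{Conclusion.} For almost every $h$, take the path of Step 3, and a point $y=y_j$ beyond which all its steps lie in $F^{-1}$. From there on $h$ and $\bar h$ both decrease by one at each step. So $h^y\in Y_c$ with $c=h(y)-\bar h(y)$, and \eqref{back} gives $h^-(y)\le h(y)$. Since $h^-$ is $1$-Lipschitz,
$$h^-(e)\le h^-(y)+j\le h(y)+j=h(e).$$
It follows that $h(s^{-1})=h(e)-1$ almost everywhere. By invariance, $m(D)=0$. This completes the proofs of Theorems~\ref{rigid}, \ref{weak} and \ref{main}. \qed

\section{The growth exponent}\label{sec:exponent}

The first assertion of Theorem~\ref{growth} is part of Theorem~\ref{weak}. For the second, let $\Gamma$ have polynomial growth of degree $d\ge1$. By Gromov's theorem \cite{gromov} it is virtually nilpotent, so \S\ref{sec:metric} applies. The bound $\sigma(n)\ge cn^{d-1}$ is known (see \cite{bld}): apply to $B_n$ the isoperimetric inequality of \cite{csc}, which says that a finite set $A$ has at least $c(\#A)^{(d-1)/d}$ boundary points. We prove the upper bound.

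The directions of vectors in $\pi(\Gamma_0)$ are dense. So there is a finite set $\Sigma\subset\Gamma_0$ such that for each unit vector $v\in W_1$, some $g\in\Sigma$ satisfies
\begin{equation}\label{net}
\lambda:=\|\pi g\|\ge4\qquad\text{and}\qquad\dist(\pi g,\lambda v)\le\lambda/2.
\end{equation}
Fix an integer $M\ge2$. Call an integer $i\ge0$ a \emph{good scale} for $x\in\Gamma$ if some $g\in\Sigma$ satisfies
\begin{equation}\label{good}
|xg^k|\le|x|-k\qquad\text{for all integers $k$ with }M^i\le k\le M^{i+1}.
\end{equation}

\begin{lemma}[Most scales are good]\label{scales}
Let $I=\lfloor\log_Mn\rfloor$. As $n\to\infty$, all but $o(I)$ of the scales $0\le i<I$ are good for $x$, uniformly in $x\in S_n$.
\end{lemma}

\begin{proof}
Given $x\in S_n$, let $p_0=e,p_1,\dots,p_n$ be the prefixes of a geodesic spelling of $x^{-1}$, so that $|xp_j|=n-j$. Choose $q_j\in\Gamma_0$ at uniformly bounded distance from $p_j$, with $q_0=e$, and put $q_j=q_n$ for $j>n$. Then $\rho(q_j)\le Cj$ for a uniform constant $C$.

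Let $\eX$ be the space of all maps $\gamma:\mathbb Q_{>0}\to G$ with $\rho(\gamma(t))\le Ct$. It is compact and metrizable in the product topology, and
$$(\Theta\gamma)(t)=\delta_{1/M}\gamma(Mt)$$
defines a homeomorphism of $\eX$. The rescaled paths $\gamma_i(t)=\delta_{M^{-i}}q_{\lfloor M^it\rfloor}$ lie in $\eX$ and satisfy $\Theta\gamma_i=\gamma_{i+1}$.

Suppose the lemma fails. Then there is a sequence of points $x$, with $n\to\infty$, for each of which at least $2\epsilon I$ of the scales are not good. After passing to a subsequence, the uniform measures on $(\gamma_0,\dots,\gamma_{I-1})$ converge to a $\Theta$-invariant probability measure $\nu$ on $\eX$. By \eqref{scaling}, any limit of paths $\gamma_i$ with $i\to\infty$ and $I-i\to\infty$ is the restriction of a ray. So $\nu$ is supported on rays.

By Poincar\'e recurrence, $\nu$-almost every $\gamma$ is a limit of $\Theta^j\gamma$ along some sequence $j\to\infty$. A linear form that is bounded on $\pi\gamma$ tends to zero on $\pi\Theta^j\gamma(t)=M^{-j}\pi\gamma(M^jt)$, so it vanishes on $\pi\gamma$. Thus Lemma~\ref{straight} applies and gives a vector $v$. With $g$ as in \eqref{net},
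$$b_\gamma(t\,\pi g)\le b_\gamma(t\lambda v)+t\lambda/2\le-2t\qquad(t\ge0).$$
By Dini's theorem, for all large integers $T$,
\begin{equation}\label{open}
\dist\bigl(t\,\pi g,\gamma(T)\bigr)<T-\tfrac32t\qquad\text{for all }t\in[1,M].
\end{equation}
The set $O_T$ of $\gamma\in\eX$ that satisfy \eqref{open} for some $g\in\Sigma$ is open. Fix $T$ with $\nu(O_T)>1-\epsilon$. Far out in our sequence, $\gamma_i\in O_T$ for more than $(1-\epsilon)I$ values of $i<I$.

Consider such an $i$ with $M^iT\le n$, and write $q=q_{M^iT}$. For $M^i\le k\le M^{i+1}$, \eqref{scaling} and \eqref{open} give
$$|xg^k|\le|xq|+|q^{-1}g^k|\le(n-M^iT)+\bigl(M^iT-\tfrac32k\bigr)+o(M^i).$$
By compactness, the error term is uniform as $i\to\infty$. So all but boundedly many of these scales are good, a contradiction.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{growth}]
Give each $x\in S_n$ a code: for each $i<I$, record an element $g\in\Sigma$ satisfying \eqref{good}, or a blank if there is none. There are at most $(\#\Sigma+1)^I$ codes. Let $A\subseteq S_n$ be a nonempty set of points with the same code, and put
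$$A_i=A\cdot(B_{M^i}\cap\Gamma_0).$$
Then $A\subseteq A_0\subseteq A_1\subseteq\dots\subseteq A_I\subseteq B_{2n}$.

By \eqref{conj}, there is an integer $C_1\ge3$, independent of $M$, such that $|g^{-k}yg^k|\le k/2$ whenever $g\in\Sigma$, $y\in\Gamma_0$ and $k\ge C_1\max(1,|y|)$. Suppose that the $i$th entry of the code is $g$. For $x\in A$, $y\in B_{M^i}\cap\Gamma_0$ and $C_1M^i\le k\le M^{i+1}$,
$$|xyg^k|\le|xg^k|+|g^{-k}yg^k|\le n-k/2<n-M^i.$$
Every point of $A_i$ has length at least $n-M^i$, so $A_ig^k$ is disjoint from $A_i$.

Let $C_2=2\max_{g\in\Sigma}|g|$, and let $k$ run over the multiples of $C_1M^i$ in $[0,M^{i+1}/C_2]$. The sets $A_ig^k$ are pairwise disjoint and lie in $A_{i+1}$. There are at least $M/(C_1C_2)$ of them, so
$$\#A_i\le\frac{C_1C_2}{M}\,\#A_{i+1}.$$
At a blank we use only $\#A_i\le\#A_{i+1}$. By Lemma~\ref{scales} there are $o(I)$ blanks. Summing over codes, we get
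$$\sigma(n)\le C_3^{\,I}\,M^{-I+o(I)}\,\beta(2n),\qquad C_3=C_1C_2(\#\Sigma+1).$$
Hence
$$\limsup_{n\to\infty}\frac{\log\sigma(n)}{\log n}\le d-1+\frac{\log C_3}{\log M}.$$
The constant $C_3$ does not depend on $M$, and we let $M\to\infty$.
\end{proof}

\section{Applications}

In this section $\Gamma$ is nilpotent, and limits over spheres are taken along the set $\eR$ of Theorem~\ref{main}. In step at most two they are ordinary limits.

\subsection{Spheres versus balls}

The comparison of averages found in \cite{dlm} persists, with the growth degree in place of the rank.

\begin{corollary}
If $f$ is size-like of order $k$, then
$$\lim\frac1{n^k\beta(n)}\sum_{x\in B_n}f(x)=\frac d{d+k}\,\lim\frac1{n^k\sigma(n)}\sum_{x\in S_n}f(x).$$
\end{corollary}

\begin{proof}
By Pansu's theorem the left side is $V^{-1}\int_{\hat L}f_\infty\,d\Vol$. In polar coordinates this equals $\frac d{d+k}\int_Lf_\infty\,d\mu$. Apply Theorem~\ref{main}.
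\end{proof}

\subsection{Dead ends}

An element is a \emph{dead end} if none of its neighbors is longer than it is.

\begin{corollary}
The proportion of dead ends in $S_n$ tends to zero.
\end{corollary}

\begin{proof}
Proposition~\ref{lower} gives $\#S_n^+\ge(\kappa-o(1))n^{d-1}$, while $\sigma(n)\sim\kappa n^{d-1}$.
\end{proof}

\subsection{Sprawl}

The \emph{sprawl} of $(\Gamma,S)$, as defined in \cite{dlm}, is
$$E(\Gamma,S)=\lim_{n\to\infty}\frac1{n\,\sigma(n)^2}\sum_{x,y\in S_n}|x^{-1}y|,$$
when the limit exists. The pair is called statistically hyperbolic if $E(\Gamma,S)=2$.

\begin{corollary}
For every infinite nilpotent group of step at most two and every finite symmetric generating set, the sprawl exists, and
$$E(\Gamma,S)=\int_L\int_L\dist(x,y)\,d\mu(x)\,d\mu(y)<2.$$
In higher step the same formula holds along $\eR$. In particular, no infinite nilpotent group is statistically hyperbolic.
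\end{corollary}

\begin{proof}
By \eqref{scaling}, $|x^{-1}y|/n=\dist(\delta_{1/n}x,\delta_{1/n}y)+o(1)$ uniformly on $S_n\times S_n$. The formula follows because $\mu_n\times\mu_n\to\mu\times\mu$. The integrand is at most $2$, and it is less than $1$ on a neighborhood of the diagonal, which has positive measure.
\end{proof}

\end{document}
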